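\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\OE}{\mathcal{O}_{\mathcal E}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Reduction of crystalline representations of large weight]{Reduction of crystalline representations of large weight and Hermite--Pad\'e approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

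\begin{document}
\maketitle

\section{Introduction}

Fix an odd prime $p$, a finite extension $K$ of $\Q_p$, and a large coefficient field $E/\Q_p$ with ring of integers $\cO$ and residue field $\F$. Let $V$ be a crystalline representation of $G_K$ over $E$ of dimension $n\geq2$, with Hodge--Tate weights in $[0,h]$. It is determined by the filtered $\varphi$-module $D=\mathrm{D_{cris}}(V^*)$. We want to read off its semisimplified reduction $\bar V$ from $D$.

For $K$ unramified and $h\leq p-2$ this is done by Fontaine--Laffaille theory \cite{FL}. For larger weights the explicit results are of the following kinds.
\begin{itemize}
\item $n=2$ and $K=\Q_p$, so that $V=V_{k,a_p}$ up to twist. Answers are known for small weights \cite{Br}, small slopes \cite{BG, BGR}, large slopes \cite{BLZ, BL}, weights $p$-adically close to a small weight $k>2v(a_p)+2$ \cite{Bh}, and most cases of fractional slope less than $p-1$ \cite{BGV}. The slopes of lifts of a reducible very generic representation are found in \cite{LTXZ}. Apart from the large slope results, all of these use the $p$-adic Langlands correspondence for $\GL_2(\Q_p)$.
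\item $n=2$ and $K$ unramified, for parameters of large valuation \cite{Do, Gu1} or certain weights less than $2p$ \cite{Gu2}.
\item $n=3$ and $K=\Q_p$, for certain weights less than $2p$ \cite{Liu}.
\end{itemize}
For general $n$ there are local models when the weights are small compared to $p$ \cite{LLHLM}, and constraints on $\bar V$ in terms of the weights \cite{BGK}. This leaves two questions:
\begin{enumerate}
\item Is there a Fontaine--Laffaille recipe for weights much larger than $p$?
\item Is there a formula for $\bar V$ when weights, slopes and dimension are all unbounded?
\end{enumerate}
We answer both in a wide range, for every $n$ and every $K$. In this introduction we take $K=\Q_p$. The general statements are Theorems \ref{FLK} and \ref{formulaK}.

Let $h_1\leq\dots\leq h_n$ be the weights of $V$. Let $\alpha_1,\dots,\alpha_n$ be the eigenvalues of $\varphi$, with valuations $\nu_1\leq\dots\leq\nu_n$. Put
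$$\sigma_i=\sum_{j\leq i}(\nu_j-h_j),\qquad \eta=\min_{1\leq i<n}\,(h_{i+1}-h_i-2\sigma_i),\qquad \ell=3+\lfloor\log_ph\rfloor .$$
We assume $\eta>0$, which makes the $\nu_i$ distinct. For $V_{k,a_p}$ we then have $\eta=k-1-2v(a_p)$. We say that $V$ is in \emph{Gouv\^ea's range} if $\sigma_i\leq (h_{i+1}-h_i)/(p+1)$ for all $i<n$. For $n=2$ this is where almost all slopes of modular forms of level prime to $p$ are expected to lie \cite{Go}.

Choose eigenvectors $\be_i$, and a basis $\xi_j=\sum_i\xi_{ji}\be_i\in\mathrm{Fil}^{h_j}D$ adapted to the filtration. For $a\in\Z^n$ consider the $E[u]$-module of Hermite--Pad\'e approximants
$$L(a)=\Big\{y\in\bigoplus_i u^{a_i}E[u]\ :\ (u+p)^{h_j}\text{ divides }\sum_i\xi_{ji}y_i\text{ for all }j\Big\}.$$
We identify vectors with diagonal matrices, and write $\OE$ for the $p$-adic completion of $\cO((u))$. If the columns of $Y$ form a basis of $L(a)$, put
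$$C=\alpha^{-1}\,(u^{-a}Y)|_{u=0},\qquad B=Y^{-1}u^{pa}C .$$
Call $Y$ \emph{strongly divisible of type $a$} if $B\in\GL_n(\OE)$ and $pC^{-1}aC$ is integral. The classical strongly divisible lattices give such bases with $a=0$. We prove that they also exist for every strictly increasing $a$. The \emph{spread} of a real vector is its largest entry minus its smallest. Below, $c$ and $c'$ are constants depending only on $n$.

\begin{thm}\label{FLQ}
Suppose that $p\geq c\ell$ and $\eta\geq 2p$. Then there is a strictly increasing $a\in\Z^n$ with the following property. For every strongly divisible $Y$ of type $a$, the \'etale $\varphi$-module of $V$ has a Frobenius matrix congruent to $B$ modulo $p^{\lceil p/5n\rceil}$. In particular $\bar B$ determines $\bar V$.

In Gouv\^ea's range one may take $a=\lfloor \nu/(p-1)+t\rfloor$, where $t\in[0,1)$ is chosen so that $a-\nu/(p-1)$ has spread at most $1-1/n$. In general $a$ is found by a finite iteration.
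\end{thm}

So the weights may be exponentially large in $p$, and nothing is assumed about the position of the filtration or about $\bar V$. Under a genericity condition we obtain a closed formula, with no upper bound on the weights. For $a\leq b$ in $\Z^n$ with $\sum(b_i-a_i)=\sum h_j$, put
$$\tau(a,b)=\det\left(\binom tq(-p)^t\,\xi_{ji}\right).$$
Here the rows are the pairs $(j,q)$ with $0\leq q<h_j$, and the columns are the pairs $(i,t)$ with $a_i\leq t<b_i$.

Let $\eps_i$ be the standard basis. A \emph{chain} is a sequence $a^0,\dots,a^n=a^0+(1,\dots,1)$ in $\Z^n$ with steps $a^k=a^{k-1}+\eps_{i(k)}$. Its \emph{alcove} is
$$\mathfrak a=\{a^0+\gamma\ :\ \gamma_{i(1)}>\dots>\gamma_{i(n)}>\gamma_{i(1)}-1\}\subset\mathbb R^n.$$
For any chain, Lemma \ref{regular} lets us scale the $\be_i$ so that $|\tau(a^k,b)|$ is maximal at a single $b=b^k$, and so that
$$\lambda_{i(k)}=\pm\frac{\tau(a^k,b^k)}{\alpha_{i(k)}\,\tau(a^{k-1},b^{k-1})}$$
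is a unit for each $k$. The lemma specifies the signs, and shows that $b^k=b^{k-1}+\eps_{w(i(k))}$ for a permutation $w$.

Let $\omega_d$ be the character of $G_{\Q_{p^d}}$ given by its action on a $(p^d-1)$-th root of $-p$. Let $\mathrm{unr}(x)$ be the unramified character sending geometric Frobenius to $x$.

\begin{thm}\label{formulaQ}
Suppose that $\eta\geq c\ell$, that $\mathfrak a$ consists of increasing vectors, that $b^0\in p\,\mathfrak a$, and that
\begin{equation}\label{dioph}
\dist(b^0_i-b^0_j,\ p^m\Z)\geq cm\qquad(i\neq j,\ \ 1\leq m\leq\ell).
\end{equation}
Put $\mu=b^0-pa^0$. For each cycle $J$ of $w$, let $d$ be its length and pick $j\in J$. Then
$$\bar V\cong\bigoplus_J\ \mathrm{Ind}_{G_{\Q_{p^d}}}^{G_{\Q_p}}\Big(\omega_d^{\,\mu_j+p\mu_{w(j)}+\dots+p^{d-1}\mu_{w^{d-1}(j)}}\cdot\mathrm{unr}\big(\textstyle\prod_{i\in J}\bar\lambda_i\big)\Big),$$
and the summands are irreducible.
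\end{thm}

\begin{cor}\label{cor}
Suppose that $V$ is in Gouv\^ea's range, that $\eta\geq c'\ell$, and that $\dist(\nu_i-\nu_j,(p-1)\Z)\geq c'\ell$ for $i\neq j$.

(a) Theorem \ref{formulaQ} applies to any chain whose alcove contains $\nu/(p-1)$.

(b) If the $\xi_{ji}$ are fixed and the $\alpha_i$ are multiplied by $1$-units, $\bar V$ does not change.

(c) Suppose that the $\xi_{ji}$ can be chosen in a subfield $E_0$. Then the slopes can be divided into blocks, whose sizes are the dimensions of the irreducible constituents of $\bar V$, so that the sum of each block lies in $v(E_0^\times)$.
\end{cor}

\begin{remark}
(a) Part (c) is an $n$-dimensional form of the Breuil--Buzzard--Emerton conjecture. If $E_0$ is unramified and no proper subsum of the slopes is an integer, then $\bar V$ is irreducible.

(b) For $V_{h+1,a_p}$ the $\tau$ are Vandermonde determinants. Take $a^0=(0,q)$ and $a^1=(1,q)$, and write $b^0=(t,q+h-t)$ with $t<q$. If $w=1$, Lagrange interpolation gives
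$$\alpha_1\lambda_1=p^t\binom{q-1}{t}\Big/\binom{q+h-t-1}{t}.$$
For $t=1$ this yields the unramified constant of \cite{BGR}. If $w\neq1$, the exponent of $\omega_2$ agrees with that of \cite[Thm.~1.1(i)]{BGV}.

(c) The problem is not solved in full. We do not treat small $\eta$. For weights beyond the bound of Theorem \ref{FLQ}, the hypotheses of Theorem \ref{formulaQ} have to be checked on the determinants, and they can fail. The constants are effective, but we have not computed them.
\end{remark}

The matrix $Y$ is a basis of Kisin's vector bundle \cite{Ki} on an annulus, and $B$ is the leading part of its Frobenius matrix. We bound the remainder using the differential equation of $Y$ and a theorem of Dwork and Robba \cite{DR}. The loss is only logarithmic in $h$.

Several ideas are borrowed. The iteration on lattices goes back to Laffaille \cite{La}; see also Genestier and Lafforgue \cite{GL}. Sorting exponents modulo $p^m$ comes from Dwork's proof of the $p$-adic Fuchs theorem \cite{Dw}. The last approximation step is in the spirit of \cite{BL}, and the use of alcoves is modelled on \cite{LLHLM}. For $n=2$ the Pad\'e approximants are hypergeometric polynomials, and such polynomials also appear in unpublished work of Yamashita and Yasuda on $\bar V_{k,a_p}$.

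\section{Basics}

\subsection{Notation}
From now on $K$ is arbitrary, with uniformizer $\pi$, ramification index $e$ and residue degree $f$. We normalize $v(\pi)=1$, and take $\pi=-p$ if $K=\Q_p$. The field $E$ is enlarged whenever necessary.

Write $D=\bigoplus_{s\in\Z/f}D_s$ with $\varphi(D_s)=D_{s+1}$. Each $s$ lies below $e$ embeddings $\iota:K\to E$. Each of these gives a filtration of $D_s$, with jumps $0\leq h_{\iota,1}\leq\dots\leq h_{\iota,n}\leq h$ and an adapted basis $\xi_{\iota,j}$. Put $\pi_\iota=\iota(\pi)$ and $h_{s,i}=\sum_{\iota\mid s}h_{\iota,i}$.

For a vector $x$ put $x_{[i]}=x_1+\dots+x_i$ and $\Delta_ix=x_{i+1}-x_i$. For a matrix $Z$, let $Z_{[i]}$ be the wedge of its first $i$ rows. Let $\nu_1\leq\dots\leq\nu_n$ be the valuations of the eigenvalues of $\varphi^f$ on $D_s$, and put
$$\sigma_i=\nu_{[i]}-\sum_sh_{s,[i]},\qquad \eta=\min_{s,\ 1\leq i<n}(\Delta_ih_s-2\sigma_i).$$
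Weak admissibility gives $\sigma_i\geq0$ and $\sigma_n=0$, so $\Delta_i\nu\geq\sum_s\Delta_ih_s-2\sigma_i\geq\eta$. We assume $\eta>0$. Then there is an \emph{eigenbasis} $\be_{s,i}$, with
$$\varphi(\be_{s,i})=\alpha_{s,i}\be_{s+1,i},\qquad \nu_{s,i}:=v(\alpha_{s,i}),\qquad \sum_s\nu_{s,i}=\nu_i .$$
It is unique up to scaling. Put $\sigma_{s,i}=\nu_{s,[i]}-h_{s,[i]}$, so that $\sum_s\sigma_{s,i}=\sigma_i$. We drop the index $s$ when it is fixed.

Put $\nabla=u\,d/du$ and $v_r(\sum c_tu^t)=\min(v(c_t)+rt)$. Rational exponents $t$ are allowed. We extend $v_r$ to quotients, and to matrices by taking the minimum over the entries. For a finite sum, $v_r$ is concave in $r$, and it is nondecreasing if there are no negative exponents. A matrix $B$ of rational functions lies in $\GL_n(\OE)$ exactly when $v_0(B^{\pm1})\geq0$.

\subsection{The Pad\'e modules}
Identify $D_s^*$ with $E^n$ by the dual eigenbasis. Put
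\begin{gather*}
L_s=\{y\in E[u^{\pm1}]^n:(u-\pi_\iota)^{h_{\iota,j}}\text{ divides }\langle\xi_{\iota,j},y\rangle\text{ for all }\iota\mid s\text{ and all }j\},\\
L_s(a)=L_s\cap u^aE[u]^n,\qquad P_s=\prod_{\iota\mid s}(u-\pi_\iota),\qquad \Pi_{s,i}=\prod_{\iota\mid s}(1-u/\pi_\iota)^{h_{\iota,[i]}} .
\end{gather*}
The module $L_s(a)$ contains $P_s^hu^aE[u]^n$ and is stable under $P_s\nabla$. Every $i\times i$ minor of a matrix with columns in $L_s$ is divisible by $\Pi_{s,i}$. A square matrix $Y$ with columns in $L_s(a)$ is a basis if and only if $\det Y\in E^\times u^{a_{[n]}}\Pi_{s,n}$. For a basis, $P_sY^{-1}\nabla Y$ is polynomial, and so
\begin{equation}\label{conn}
v_0(Y^{-1}\nabla Y)\geq0\ \Longrightarrow\ v_1(Y^{-1}\nabla Y)\geq-e .
\end{equation}

Given $a=(a_s)\in(\Z^n)^f$ and bases $Y_s$ of $L_s(a_s)$, put
\begin{gather*}
C_s=\alpha_s^{-1}(u^{-a_s}Y_s)|_{u=0},\\
A_{s+1}=Y_{s+1}^{-1}\,\alpha_s^{-1}Y_s(u^p),\qquad B_{s+1}=Y_{s+1}^{-1}\,u^{pa_s}C_s .
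\end{gather*}
We call $Y$ \emph{strongly divisible of type $a$} if, for all $s$, we have $B_s\in\GL_n(\OE)$ and $pC_s^{-1}a_sC_s\in\mathrm M_n(\cO)$. Scaling $\be_{s,i}$ scales the $i$-th rows of $Y_s$ and $C_{s-1}$. It does not affect $A$, $B$ or this definition.

The space $Q_s=E[u^{\pm1}]^n/L_s$ has dimension $h_{s,[n]}$. For $a\leq b$ with $(b-a)_{[n]}=h_{s,[n]}$, let $\tau_s(a,b)$ be the determinant of the monomials $u^t\eps_i$, $a_i\leq t<b_i$, in a fixed basis of $Q_s$. Now fix a chain $a_s^\bullet$ for each $s$. The eigenbasis is \emph{balanced} if
$$\max_b|\tau_s(a_s^k,b)|=|\alpha_{s,i_s(k)}|\cdot\max_b|\tau_s(a_s^{k-1},b)|\qquad\text{for all }s\text{ and }1\leq k\leq n.$$
It is \emph{regular} if each maximum is attained at a single $b=b_s^k$.

\subsection{Results that we use}\label{cited}
Let $K_\infty$ be obtained by adjoining a compatible system of $p$-power roots of $\pi$. Let $\mathbf D(V)$ be the covariant \'etale $\varphi$-module of $V|_{G_{K_\infty}}$. The group $G_{K_\infty}$ maps onto the tame quotient of $G_K$. Hence the reduction of any \'etale lattice in $\mathbf D(V)$ determines $\bar V$.

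Let $\mathcal M$ be the dual of the vector bundle that Kisin attaches to $D$. It lives on $f$ copies of the open unit disc. By \cite[\S1.2, Thm.~1.3.8, Lemma 1.3.13, Prop.~2.1.5]{Ki}:
\begin{itemize}
\item on $1/p<v(u)<\infty$ it is generated by the $L_s$;
\item the map $y_s(u)\mapsto\alpha_s^{-1}y_s(u^p)$ gives $\varphi^*\mathcal M\cong\mathcal M$ on $0<v(u)<1$;
\item over the Robba ring it has an \'etale model over the bounded subring, whose base change to $\OE[1/p]$ is $\mathbf D(V)$.
\end{itemize}
Such an \'etale model is unique \cite[Thm.~1.6.5]{Ke}. Thus $A$ is the Frobenius matrix of $\mathcal M$ on $1/p<v(u)<1$.

We also use the bound of Dwork and Robba \cite[Thm.~3.1]{DR}, in the following form. Let $\mathcal W\subset E(u)$ be an $E$-subspace of dimension at most $n$. For each $q\geq1$ there are $g_{q,j}\in E(u)$ with
\begin{equation}\label{DR}
\binom\nabla q y=\sum_{j=0}^{n-1}g_{q,j}\nabla^jy\quad(y\in\mathcal W),\qquad v_1(g_{q,j})\geq-(n-1)e\lfloor\log_pq\rfloor .
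\end{equation}

\section{Computations}

\subsection{Lattices and their reductions}
Fix $s$ and a chain $a^\bullet$. Let $\Omega^k\subset Q$ be the image of $u^{a^k}\cO[u]^n$. It is a lattice, and $\Omega^k\otimes\F=u^{a^k}\F[u]^n/\bar L^k$, where $\bar L^k$ is the reduction of the set of integral elements of $L(a^k)$. Each quotient $\bar L^{k-1}/\bar L^k$ has length one, and $\bar L^n=u\bar L^0$.

For any ordering of the coordinates, $\bar L^k$ has a triangular basis with diagonal entries $u^{b_i}$. The monomials $u^t\eps_i$ with $a_i^k\leq t<b_i$ then form a basis of $\Omega^k$. So the set $\mathcal B^k$ of maximizers of $|\tau(a^k,\cdot)|$ consists of those $b$ whose monomials form a basis of $\Omega^k$. For $I\subset\{1,\dots,n\}$, let $\bar L^k_I$ be the part of $\bar L^k$ supported on $I$. Choosing an ordering that begins with $I$, we find
\begin{equation}\label{face}
\max_{b\in\mathcal B^k}\ \sum_{i\in I}b_i=\mathrm{ord}_u\det\bar L_I^k .
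\end{equation}
The module $\Omega^{k-1}/\Omega^k$ is generated by $u^{a^0_i}\eps_i$, where $i=i(k)$. So being balanced means that the coefficients of this monomial in the integral elements of $L(a^{k-1})$ form the ideal $\alpha_i\cO$.

\begin{lemma}\label{exist}
(a) If every $a_s$ is strictly increasing, there is a strongly divisible $Y$ of type $a$.

(b) For any chains $a_s^\bullet$ there is a balanced eigenbasis.
\end{lemma}

\begin{proof}
In (b) put $a_s=a_s^0$. For a lattice $\Lambda\subset E^n$ put
\begin{gather*}
N_s(\Lambda)=L_s(a_s)\cap u^{pa_{s-1}}\Lambda[u^{\pm1}],\\
\Psi_s(\Lambda)=\{\alpha_s^{-1}(u^{-a_s}y)|_{u=0}:y\in N_s(\Lambda)\}.
\end{gather*}
The module $N_s(\Lambda)$ is the intersection of a lattice over $E[u]$ with a lattice over the valuation ring of $v_0$. It is therefore reflexive over $\cO[u]$, hence projective, hence free by Seshadri's theorem \cite{Se}. Any basis $Y_s$ of it is a basis of both lattices. Let $\vol$ denote the valuation of the determinant of a basis. The shape of $\det Y_s$ gives
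\begin{equation}\label{vol}
\vol\,\Psi_s(\Lambda)=\vol\,\Lambda+h_{s,[n]}-\nu_{s,[n]} .
\end{equation}

In (a) we use only lattices $\Lambda$ stable under $pa_{s-1}$. Then $N_s(\Lambda)$ is stable under $P_s\nabla$. As $v(P_s(0))=v(p)$, the lattice $\Psi_s(\Lambda)$ is stable under $pa_s$. In (b) we use only diagonal lattices, and we replace $\Psi_s(\Lambda)$ by its associated graded for the flag $\langle\eps_{i(k)},\dots,\eps_{i(n)}\rangle$. In both cases the class of lattices is closed under sums, and we need a fixed point of $\Psi=\Psi_f\circ\dots\circ\Psi_1$. This map preserves inclusions, and it preserves volume because $\sigma_n=0$. So the sum of the lattices in a periodic orbit is fixed. It remains to show that orbits are finite.

In this proof, ``bounded'' means bounded in terms of $D$ and $a$. Put $\vol_I\Lambda=\vol(\pr_I\Lambda)$ and $x_i=\vol_{\{i\}}\Lambda$. In case (a) the coordinate projectors are polynomials in $pa_{s-1}$. So in both cases $\Lambda$ is at bounded distance from a diagonal lattice, and $\vol_I\Lambda-\sum_Ix_i$ is bounded. Since $P_s^hu^{a_s}E[u]^n\subset L_s(a_s)$, each $\Psi_s$ moves $\Lambda$ a bounded distance.

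\underline{Claim}: If $\min_{j\notin I}x_j-\max_{i\in I}x_i$ is large enough, then $\vol_I\Psi(\Lambda)\geq\vol_I\Lambda$.

The part of $L_s$ supported on $I$ is the Pad\'e module of the quotient $D^I$ of $D$ by the eigenvectors with index outside $I$. Let $N_s^I$ and $\Psi_s^I$ be the corresponding constructions. Fix an $E[u]$-linear section $\Sigma$ of $L_s(a_s)\to\pr_{I^c}L_s(a_s)$. Let $y\in N_s(\Lambda)$ and $y'=\Sigma(\pr_{I^c}y)$. Then $v_0(y')$ is at least $\min_{j\notin I}x_j$ minus a bounded amount. Hence $y-y'\in N_s^I(\pr_I\Lambda)$, and $\pr_I\alpha_s^{-1}(u^{-a_s}y')|_{u=0}$ lies in $\Psi^I_s(\pr_I\Lambda)$. Therefore $\pr_I\Psi_s(\Lambda)\subset\Psi_s^I(\pr_I\Lambda)$. Passing to the associated graded can only increase $\vol_I$. Now sum \eqref{vol} for $D^I$ over $s$. The Hodge degree of a quotient of $D$ is at least its Newton degree, and the claim follows.

Put $\Theta(\Lambda)=\min_I\big(\vol_I\Lambda+R\,|I|(n-|I|)\big)$ with $R$ large. Suppose that the minimum for $\Psi(\Lambda)$ is attained at a proper nonempty $I$. Comparing $I$ with $I\cup\{j\}$ and with $I\setminus\{i\}$ shows that $x_j-x_i\geq2R$ up to a bounded error, for $i\in I$ and $j\notin I$. So the claim applies, and $\Theta(\Psi\Lambda)\geq\Theta(\Lambda)$. If $I$ is empty or full, this inequality is clear. Thus along an orbit the $x_i$ are bounded below and the volume is constant. Only finitely many lattices have these properties.
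\end{proof}

\begin{lemma}\label{regular}
For any chains there is a regular balanced eigenbasis. For such a basis, and each $s$, there is a permutation $w$ with $b^k=b^{k-1}+\eps_{w(i(k))}$.

For $i=i(k)$, there is a unique $y_i\in L$ whose $j$-th coordinate has exponents in $[a_j^{k-1},b_j^k)$ for all $j$, and whose coefficient of $u^{b^0_{w(i)}}\eps_{w(i)}$ is $1$. Write $\alpha_i\lambda_i$ for its coefficient of $u^{a_i^0}\eps_i$. Then $\lambda_i$ is a unit, and
$$\alpha_i\lambda_i=\pm\tau(a^k,b^k)/\tau(a^{k-1},b^{k-1}).$$
The matrix $Y=(y_1,\dots,y_n)$ is a basis of $L(a^0)$. It is integral and reduces to $u^{b^0}w$, where $w\eps_i=\eps_{w(i)}$.
\end{lemma}

\begin{proof}
By \eqref{face} for singletons, regularity means that every $\bar L^k$ is spanned by monomials. Choose a balanced basis with $\sum_{s,k}|\mathcal B_s^k|$ minimal. Put
$$\theta_s(I)=\{i_s(k):\bar L_{s,I}^{k-1}\neq\bar L_{s,I}^k\}.$$
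This map preserves inclusions and cardinalities.

Suppose that $\theta_s(I_s)=I_{s+1}$ for all $s$. Multiply the $\be_{s,i}$ with $i\in I_s$ by a scalar of small valuation $\rho>0$. By \eqref{face}, the valuation of the $k$-th ratio of maxima changes by $\rho(1_{I_s}(i)-1_{I_{s+1}}(i))$, where $i=i_s(k)$. So does $\nu_{s,i}$. The new basis is therefore balanced, and $\mathcal B_s^k$ has shrunk to the subset where $\sum_{I_s}b_i$ is maximal. By minimality this sum is constant on $\mathcal B^k_s$. As $b_{[n]}$ is constant too, \eqref{face} gives $\theta_s(I_s^c)=I_{s+1}^c$.

On singletons, $\theta$ is a self-map of the set of pairs $(s,i)$. Its periodic points form a family $(I_s)$ as above. The complement is stable and has no periodic point, so it is empty. Thus each $\theta_s$ is bijective on singletons. The generators of the $\bar L^0_{\{i\}}$ therefore leave the chain $\bar L^0\supset\dots\supset\bar L^n=u\bar L^0$ at $n$ different steps. So they generate $\bar L^0$, and every $\bar L^k$ is spanned by monomials. This proves regularity.

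For any regular basis we have $\bar L^k=u^{b^k}\F[u]^n$, so $b^\bullet$ is a chain. The monomials between $a^{k-1}$ and $b^{k-1}$ form a basis of $\Omega^{k-1}$. Hence $y_i$ exists, is unique and is integral. Its reduction lies in $\bar L^{k-1}$, so it is a monomial. Cramer's rule gives $\alpha_i\lambda_i$. Finally $\det Y$ has degree $b^0_{[n]}=a^0_{[n]}+h_{s,[n]}$, so $Y$ is a basis.
\end{proof}

\subsection{Estimates in characteristic $0$}
From here on, the constants implied by $O(\cdot)$ depend only on $n$ and $[K:\Q_p]$. The constant $c$ is large compared to all of them. We assume $p\geq c$, which follows from the hypotheses of each main result.

\begin{lemma}\label{proj}
Let $Z$ be an invertible matrix whose $j$-th column lies in $u^{\gamma_j}E[u^{\pm1}]^n$, with $\gamma_j\in\Z_{(p)}$. Suppose $v_1(Z^{-1}\nabla Z)\geq-\kappa$, where $\kappa\geq0$. Form $Z'$ by keeping in each column only the terms with exponent in one coset of $p^m\Z$. Then $v_1(Z^{-1}Z')\geq-(n-1)(\kappa+em)$.
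\end{lemma}

\begin{proof}
Let $\sum c_q\binom tq$ be the Mahler expansion of the indicator function of a coset of $p^m\Z$ in $\Z$. The $p^m$-th difference operator is divisible by $p$ on $p^m$-periodic functions, so $v(c_q)\geq e\lfloor q/p^m\rfloor$. Since $p\geq n$, we have $\lfloor q/p^m\rfloor-(n-1)\lfloor\log_pq\rfloor\geq-(n-1)m$ for all $q\geq1$.

Let $z_j$ be the $j$-th column, and apply \eqref{DR} to the span of the entries of $u^{-\gamma_j}z_j$. We get $z_j'=\sum_{i<n}g_i(\nabla-\gamma_j)^iz_j$, with $g_i$ in the completion of $E(u)$ and $v_1(g_i)\geq-(n-1)em$. By induction on $i$, $v_1(Z^{-1}(\nabla-\gamma_j)^iz_j)\geq-i\kappa$.
\end{proof}

We study families of matrices $Z_s=\alpha_s\lambda_su^{\ba_s}F_s$ with the following properties, and call them \emph{frames}.
\begin{itemize}
\item $\lambda_s$ is a diagonal matrix of units. The vector $\ba_s\in\Z_{(p)}^n$ is strictly increasing, with entries in $[-ph,ph]$.
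\item The $j$-th column of $Z_s$ lies in $u^{\ba_{s,j}}L_s$. The matrix $F_s-1$ has only positive exponents, and $\det F_s=\Pi_{s,n}$.
\item $v_0(Z_s^{\pm1})\geq-O(\ell)$ and $v_1(Z_s^{-1}\nabla Z_s)\geq-O(\ell)$.
\end{itemize}
Only two kinds of frames occur.

\emph{First kind.} Let $\mathcal A$ be the set of $a\in(\Z^n)^f$ with strictly increasing components and entries in $[-ph,ph]$. Let $Y$ be strongly divisible of type $a\in\mathcal A$. Scale the eigenbasis so that every row of every $C_s$ has valuation $0$. The $i$-th coordinate projector is $\prod_{j\neq i}(pa-pa_j)/(pa_i-pa_j)$, and $pa$ preserves $C\cO^n$. Hence $v(C^{\pm1})\geq-O(\ell)$. From $Y_{s+1}=u^{pa_s}C_sB_{s+1}^{-1}$ we get $v_0(Y^{\pm1})\geq-O(\ell)$ and $v_0(Y^{-1}\nabla Y)\geq0$. By \eqref{conn}, $Z=YC^{-1}$ is a frame with $\ba=a$ and $\lambda=1$.

\emph{Second kind.} Let $Y$ be as in Lemma \ref{regular}. Let $\ba=a^0+\gamma$ be a point of the alcove that satisfies the first condition above. Put $\bb=b^0+w\gamma$ and $Z=Yu^\gamma$. The supports of the $y_i$ show that
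\begin{equation}\label{two}
Z=\alpha\lambda u^{\ba}F=u^{\bb}F^\infty w,
\end{equation}
where $F-1$ has only positive exponents and $F^\infty-1$ only negative ones. By \eqref{conn}, $v_1(Z^{-1}\nabla Z)\geq-e-1$. So $Z$ is a frame.

For any frame put
$$\delta_{s,i}=-v_1((F_s)_{[i]}),\qquad \beta_{s,i}=\ba_{s,i}+\nu_{s,i}-\delta_{s,i}+\delta_{s,i-1}.$$
Then $\delta_0=\delta_n=0$ and $\beta_{[i]}=v_1(Z_{[i]})$.

\begin{prop}\label{frame}
Every frame has the following properties.

(a) $\delta_{s,i}\geq0$, and both $\delta_{s,i}$ and $\nu_{s,i}$ are $O(h)$. For all $s,s'$ and $1\leq i<n$,
$$\Delta_i(\beta_{s'}-\ba_{s'})\geq\eta+2\delta_{s,i}-O(\ell).$$

(b) Let $U_{ij}$ be the term of $F_{ij}$ of exponent $\ba_j-\ba_i$. Then $U$ is upper unipotent, and $F=UG$ with
$$v_1(G^{\pm1})\geq-O(\ell),\qquad v_1(U_{ij})\geq-\delta_i-O(\ell).$$

(c) $\delta_{s,i}\leq\max(0,\ \sigma_{s,i}-\Delta_i\ba_s)+O(\ell)$.

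(d) There is a constant lower unipotent $\Gamma$ such that $Z=\Gamma u^\beta S$ with $v_1(S^{\pm1})\geq-O(\ell)$. Any such $\Gamma$ satisfies
$$v(\Gamma_{i+1,j})\geq\beta_{i+1}-\beta_j-\delta_i-O(\ell)\qquad(j\leq i).$$

(e) Let $0\leq\rho\leq1$, and suppose that $\delta_i\leq(1-\rho)\Delta_i\beta+O(\ell)$ for all $i$. Then $v_\rho((u^{-\beta}Z)^{\pm1})\geq-O(\ell)$. This applies to all $\rho\leq1/2$.
\end{prop}

\begin{proof}
(a) The principal minor in $F_{[i]}$ has constant term $1$, so $\delta_i\geq0$. The vector $F_{[i]}/\Pi_i$ is a finite sum without negative exponents. We have $v_1(\Pi_i)=0$ and
\begin{equation}\label{quot}
v_0(F_{[i]}/\Pi_i)\geq-\sigma_{s,i}-O(\ell).
\end{equation}
Hence $t_{s,i}:=\sigma_{s,i}-\delta_{s,i}\geq-O(\ell)$. Now $\sum_s(t_{s,i}+\delta_{s,i})=\sigma_i=O(h)$. This gives the bounds $O(h)$, and also $t_{s',i}+\delta_{s,i}\leq\sigma_i+O(\ell)$. To conclude, use
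$$\Delta_i(\beta_{s'}-\ba_{s'})=\Delta_ih_{s'}+t_{s',i+1}-2t_{s',i}+t_{s',i-1}.$$

(b) Form $F'$ by keeping in $F_{ij}$ the exponents in $\ba_j-\ba_i+p^\ell\Z$. As $p^\ell\geq3ph$, we have $F'\equiv U$ modulo $u^{ph}$. By Lemma \ref{proj}, $H=F^{-1}F'$ has $v_1(H)\geq-O(\ell)$. Since $\det F$ is a unit of $\cO[[u/\pi]]$, this bound holds for each term of the expansion of $H$ at $0$.

Modulo $u^{ph}$ we have $G=U^{-1}F\equiv H^{-1}\equiv\det F\cdot\mathrm{adj}\,H$. This bounds the terms of $G$ of exponent less than $ph$. The other terms have $v_1\geq ph+v_0(G)\geq ph-O(h)\geq0$. As $\det G=\Pi_n$, the bound for $G^{-1}$ follows. Finally, for $j>i$, the entry $U_{ij}$ is the coordinate of $U_{[i]}=F_{[i]}\cdot\wedge^iG^{-1}$ at the columns $1,\dots,i-1,j$.

(c) We have $F_{[i]}\equiv G_{[i]}$ modulo $u^{\Delta_i\ba}$. So the terms of $F_{[i]}/\Pi_i$ of exponent less than $\Delta_i\ba$ have $v_1\geq-O(\ell)$. By \eqref{quot}, the others have $v_1\geq\Delta_i\ba-\sigma_{s,i}-O(\ell)$.

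(d) By (b), $Z=\Xi\,(u/\pi)^{\ba}G$ with $\Xi$ constant. The Iwasawa decomposition writes $\Xi$ as the product of a lower unipotent $\Gamma$, a diagonal matrix and an element of $\GL_n(\cO)$. As $v_1(Z_{[i]})=\beta_{[i]}$, the diagonal entries have valuations $\beta_i+O(\ell)$. This proves existence.

By (b), the wedge of the last $n-i$ rows of $Z$ has $v_1$ equal to $\beta_{i+1}+\dots+\beta_n-\delta_i+O(\ell)$. The same is then true of $\Gamma u^\beta$. Its minor in these rows and the columns $j,i+2,\dots,n$ is $\Gamma_{i+1,j}u^{\beta_j+\beta_{i+2}+\dots+\beta_n}$. This gives the bound.

(e) By (a), $\Delta_i\beta\geq2\delta_i-O(\ell)$, which proves the last sentence. Together with (d) and the hypothesis, it gives $v(\Gamma_{ij})\geq\rho(\beta_i-\beta_j)-O(\ell)$ and $v(\Gamma^{\pm1})\geq-O(\ell)$. The $j$-th row of $\Gamma^{-1}Z$ thus has $v_0\geq-O(\ell)$ and $v_1\geq\beta_j-O(\ell)$. By concavity it has $v_\rho\geq\rho\beta_j-O(\ell)$. Multiplying by $\Gamma$ gives the bound for $u^{-\beta}Z$. The determinant of this matrix has $v_\rho=(1-\rho)\,v_0(\det Z)=O(\ell)$, so the inverse is bounded too.
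\end{proof}

Suppose that vectors $z_s$ satisfy $pz_{s-1}-z_s=\beta_s-\ba_s+O(\ell)$. Then $z_s=\sum_{m\geq1}p^{-m}(\beta-\ba)_{s+m}+O(\ell/p)$, and part (a) gives
\begin{equation}\label{gap}
\tfrac{p-1}2\,\Delta_iz_{s'}\geq\delta_{s,i}+\eta/2-O(\ell)\qquad\text{for all }s,s'.
\end{equation}
For a strongly divisible $Y$ of type $a\in\mathcal A$, define its \emph{centre} $z(Y)$ by $pz_{s-1}-z_s=\beta_s-a_s$, using its frame of the first kind.

\begin{lemma}\label{lip}
Let $Y,Y'$ be strongly divisible of types $a,a'\in\mathcal A$. In the supremum norm,
$$|z(Y)-z(Y')|=O\big(\ell\,(1+|a-a'|)/p\big).$$
\end{lemma}

\begin{proof}
The types $\min(a+m,\max(a,a'))$, $m\geq0$, lie in $\mathcal A$ and join $a$ to $\max(a,a')$. The same works for $a'$. By Lemma \ref{exist}, we may therefore assume that $\epsilon=a'-a$ has entries in $\{0,1\}$. We must show $\beta'-\beta=O(\ell)$.

Let $Z,Z'$ be the two frames. In the coordinates used for $Z$, the second one becomes $T_sZ_s'=\alpha_su^{a_s'}F_s''T_{s+1}$, with $T_s$ diagonal and $F_s''\equiv1$ modulo $u$. Put $x_s=v(T_s)$, and let $m_j(x)$ be the sum of the $j$ smallest entries of $x$. The matrix
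$$g=Z_s^{-1}T_sZ_s'=F_s^{-1}u^{\epsilon_s}F_s''\,T_{s+1}$$
is polynomial, since $L_s(a_s')\subset L_s(a_s)$. By Proposition \ref{frame}(e),
$$v_\rho(\wedge^jg)=m_j\big(x_s+\rho(\beta_s'-\beta_s)\big)+O(\ell)\qquad(0\leq\rho\leq1/2).$$
On the other hand $u^{-\epsilon/2}F^{-1}u^\epsilon F''u^{-\epsilon/2}\equiv1$ modulo $u^{1/2}$. So the principal minor of $g$ indexed by $J$ has lowest term $\prod_{i\in J}T_{s+1,i}u^{\epsilon_{s,i}}$. Therefore
$$m_j(x_s)-O(\ell)\leq v_0(\wedge^jg)\leq v_\rho(\wedge^jg)\leq m_j(x_{s+1})+n .$$
Going around $\Z/f$, we see that all these quantities agree up to $O(\ell)$. Hence for $0\leq\rho\leq1/2$, every entry of $x_s+\rho(\beta_s'-\beta_s)$ stays within $O(\ell)$ of the set of entries of $x_s$. Being continuous in $\rho$, it varies by $O(\ell)$.
\end{proof}

The next lemma removes the loss of $O(\ell)$ when \eqref{dioph} holds. Let $v'_\rho$ be the Gauss valuation in a variable $\zeta$ with $v'_\rho(\zeta)=\rho$.

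\begin{lemma}\label{fuchs}
Let $x\in\Q^n$. Let $\Phi-1$ be a matrix of finite sums of positive powers of $\zeta$, whose $(i,j)$ entry has exponents in $x_j-x_i+\Z$. Form $\Phi^{(m)}$ by keeping the exponents in $x_j-x_i+p^m\Z$, and put $H_m=\Phi^{-1}\Phi^{(m)}$. Suppose that $\det\Phi\in\cO[\zeta]$, and that for $1\leq m\leq\ell$ and $i\neq j$
$$v_0'(H_m)\geq-O(m),\qquad\dist(x_i-x_j,p^m\Z)\geq cm-1 .$$
Then $\Phi=\Phi^{(\ell)}TH_1^{-1}$, where $v_\rho'(T-1)\geq c/16$ and $v'_\rho(H_1^{\pm1})\geq-O(1)$ for all $\rho\geq1/4$.
\end{lemma}

\begin{proof}
Expand everything at $\zeta=0$. The hypothesis gives $p^m\geq cm$. The determinant of $\Phi^{(m)}$ is a polynomial in $\zeta^{p^m}$ with constant term $1$ and $v_0'\geq-O(m)$. So $v'_{1/8}(\det\Phi^{(m)}-1)>0$, and hence $v'_{1/8}(H_m^{\pm1})\geq-O(m)$.

For $m<\ell$ put $T_m=H_m^{-1}H_{m+1}=(\Phi^{(m)})^{-1}\Phi^{(m+1)}$. The exponents in the $(i,j)$ entry of $T_m-1$ are positive and lie in $x_j-x_i+p^m\Z$. So they are at least $cm-1$. It follows that
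$$v_\rho'(T_m-1)\geq(cm-1)/8-O(m)\geq c/16 .$$
Take $T=(T_1\cdots T_{\ell-1})^{-1}$.
\end{proof}

\subsection{The reduction}
Put $r=(p+1)/2p$. Then $1-r=r-1/p=(p-1)/2p$.

\begin{lemma}\label{descent}
Let $Y_s$ be bases of the $L_s(a_s)$, with Frobenius matrix $A$. Let $M_s\in\GL_n(E[u^{\pm1},P_s^{-1}])\cap\GL_n(\OE)$. Fix $\gamma_s\in\Q^n$, put $\tilde A_{s+1}=u^{-\gamma_{s+1}}A_{s+1}u^{p\gamma_s}$, and define $\tilde M$ likewise. Suppose that for all $s$
$$v_r(\tilde M_s)+v_r(\tilde M_s^{-1})\geq-\kappa,\qquad v_r(\tilde M_s^{-1}\tilde A_s-1)\geq\kappa+\theta+1,$$
where $\kappa<(p-1)/2$ and $\theta>0$. Then $\mathbf D(V)$ has a Frobenius matrix $WM$ with $v_0(W-1)\geq\theta$.
\end{lemma}

\begin{proof}
Write $\tilde A=(1+R)\tilde M$, so that $v_r(R)\geq\theta+1$. Consider tuples $X=(X_s)$ such that $u^{\gamma_s}X_su^{-\gamma_s}$ is a matrix of Laurent series converging on the circle $v(u)=r$. Put $\varphi(X)_{s+1}=X_s(u^p)$. Write $X=X_++X_-$, where $X_+$ collects the exponents that are at least $1$. Then $v_r(\varphi X_+)\geq v_r(X_+)+(p-1)/2$. So
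$$X\longmapsto R+(1+R)\tilde M\varphi(X_+)\tilde M^{-1}-X_+X_-$$
is a contraction of the ball $v_r(X)\geq\theta+1$. Its fixed point satisfies
$$\tilde A\,\varphi(1+X_+)=(1+X_+)(1+X_-)\tilde M .$$
Put $W=u^\gamma(1+X_-)u^{-\gamma}$. We have $v_\rho(X_-)\geq\theta$ for $0\leq\rho\leq r$. So $WM$ lies in $\GL_n(\OE)$ and is invertible on $0<v(u)\leq r$.

Now $Y'=Yu^\gamma(1+X_+)u^{-\gamma}$ is a basis of $\mathcal M$ on $r\leq v(u)\leq pr$, and its Frobenius matrix on the circle is $WM$. The formula $Y'=\varphi_{\mathcal M}(Y')(WM)^{-1}$ extends it to a basis on $r/p\leq v(u)\leq pr$, and by induction on $0<v(u)\leq pr$. So it spans the \'etale model of \S\ref{cited}.
\end{proof}

\begin{thm}\label{FLK}
There is a constant $c$, depending only on $n$ and $[K:\Q_p]$, such that the following holds when $p\geq c\ell$ and $\eta\geq2p$.

(a) Let $Y$ be strongly divisible of type $a\in\mathcal A$. Suppose that each $z(Y)_s-a_s$ has spread at most $1-1/2n$. Then $\mathbf D(V)$ has a Frobenius matrix congruent to $B$ modulo $\pi^{\lceil p/5n\rceil}$.

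(b) There is an $a\in\mathcal A$ such that (a) applies to every strongly divisible $Y$ of type $a$.

(c) Suppose that $f=1$ and $(p+1)\sigma_i\leq\Delta_ih_s$ for all $i<n$. Then (b) holds for any $a\in\mathcal A$ such that $a-\nu/(p-1)$ has spread at most $1-1/n$.
\end{thm}

\begin{proof}
(a) We have $\Delta_i\beta_s=p\Delta_iz_{s-1}+O(1)$. By \eqref{gap}, Proposition \ref{frame}(e) applies with $\rho=r$. So $B_s=S_su^{pa_{s-1}-\beta_s}C_{s-1}$ with $v_r(S_s^{\pm1})\geq-O(\ell)$. The vector
$$pa_{s-1}-\beta_s=p(a_{s-1}-z_{s-1})-(a_s-z_s)$$
has spread at most $(p+1)(1-1/2n)$. Hence $v_r(B_s)+v_r(B_s^{-1})\geq-\kappa$, with
$$\kappa=\frac p2-\frac p{4n}+O(\ell)<\frac{p-1}2 .$$

Next, $B_{s+1}^{-1}A_{s+1}=C_s^{-1}F_s(u^p)C_s$. Write $F=UG$, and recall that $pr-1=(p-1)/2$. As $G\equiv1$ modulo $u$, we have $v_{pr}(G-1)\geq p/2-O(\ell)$. For $j>i$, Proposition \ref{frame}(b) and \eqref{gap} give
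$$v_{pr}(U_{ij})\geq\tfrac{p-1}2(\Delta_iz-1)-\delta_i-O(\ell)\geq\tfrac{\eta-p}2-O(\ell)\geq\tfrac p2-O(\ell).$$
So Lemma \ref{descent} applies with $M=B$, $\gamma=0$ and $\theta=p/4n-O(\ell)\geq\lceil p/5n\rceil$.

(b) For each $a\in\mathcal A$ choose a strongly divisible basis, and call its centre $z(a)$. It has entries $O(h/p)$, and $\Delta_iz(a)_s\geq1$ by \eqref{gap}. So $(\lfloor z(a)_s+t_s\rfloor)_s\in\mathcal A$ for all $t_s\in[0,1)$.

Iterate $a\mapsto\lfloor z(a)\rfloor$. By Lemma \ref{lip}, a step of length $d$ is followed by one of length at most $1+(1+d)/4$. So we reach an $a$ with $|a-\lfloor z(a)\rfloor|\leq1$. Any $n$ points of $\mathbb R/\Z$ leave a gap of length at least $1/n$. We can thus choose $t_s$ so that $a'_s=\lfloor z(a)_s+t_s\rfloor$ makes the spread of $z(a)_s-a'_s$ at most $1-1/n$. Since $|a'-a|\leq2$, Lemma \ref{lip} gives $z(Y')=z(a)+O(\ell/p)$ for every strongly divisible $Y'$ of type $a'$. So $a'$ works.

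(c) Here $\Delta_i\nu\geq(p-1)\sigma_i$, so $\Delta_ia\geq\sigma_i-1$. Proposition \ref{frame}(c) gives $\delta_i=O(\ell)$. Hence $z(Y)=\nu/(p-1)+O(\ell/p)$.
\end{proof}

This proves Theorem \ref{FLQ}. We turn to the closed formula.

\begin{thm}\label{formulaK}
There is a constant $c$, depending only on $n$ and $[K:\Q_p]$, with the following property. Suppose $\eta\geq c\ell$. Take chains whose alcoves $\mathfrak a_s$ consist of increasing vectors, and a regular balanced eigenbasis. Suppose that each $b^0_{s}$ lies in $p\,\mathfrak a_{s-1}$ and satisfies \eqref{dioph}. Then $\mathbf D(V)$ contains an \'etale lattice whose reduction has a basis $\bar y_{s,i}$ with
\begin{equation}\label{answer}
\varphi(\bar y_{s,i})=\bar\lambda_{s,i}\ u^{\,pa^0_{s,i}-b^0_{s+1,i}}\ \bar y_{s+1,\,w_{s+1}^{-1}(i)} .
\end{equation}
\end{thm}

\begin{proof}
The isometry $a_s^0+\gamma\mapsto b_s^0+w_s\gamma$ takes the closure of $\mathfrak a_s$ into $p\,\mathfrak a_{s-1}$, by \eqref{dioph} with $m=1$. Dividing by $p$ gives a contraction of the product of the closed alcoves. Its fixed point consists of $\ba_s=a^0_s+\gamma_s\in\mathfrak a_s\cap\Z_{(p)}^n$ with $\bb_{s+1}=p\ba_s$.

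Since $P^h\eps_i\in L$, the vectors $b^k-a^k$ have entries in $[0,eh]$. So does their convex combination $\bb-\ba$. Hence $\ba$ and $\bb$ have entries in $[0,2eh]$, and $Z=Yu^\gamma$ is a frame of the second kind. All its exponents lie in this interval, whose length is less than $p^{\ell-1}$.

With $F$ and $F^\infty$ as in \eqref{two}, we apply Lemma \ref{fuchs} twice:
\begin{itemize}
\item to $\Phi=F_s^\infty$, with $\zeta=\pi/u$ and $x=-\bb_s$;
\item to $\Phi=F_s(u^p)$, with $\zeta=u/\pi^{1/p}$ and $x=\bb_{s+1}$.
\end{itemize}
The bounds on $H_m$ come from Lemma \ref{proj} with $\kappa=e+1$. In both cases $v_r=v'_\rho$ with $\rho=(p-1)/2p\geq1/4$. In the second case $H_1=1$ and $\Phi^{(\ell)}=U_s(u^p)$.

In the first case $\Phi^{(\ell)}=u^{-\bb}\Gamma u^{\bb}$, with $\Gamma$ constant and lower unipotent. So $Z=\Gamma u^{\bb}H_\ell^{-1}w$, and $v_1(H_\ell^{\pm1})\geq-O(\ell)$ because $v_1(\det H_\ell)=0$. Looking at $Z_{[i]}$ gives $\beta=\bb+O(\ell)$. Hence Proposition \ref{frame}(d) applies to $\Gamma$, and \eqref{gap} holds with $z=\ba$. For $j\leq i<j'$ we obtain
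\begin{align*}
v_r\big((u^{-\bb_s}\Gamma_su^{\bb_s})_{i+1,j}\big)&\geq\tfrac{p-1}{2}\Delta_i\ba_{s-1}-\delta_{s,i}-O(\ell)\geq\eta/2-O(\ell),\\
v_r\big(U_{s}(u^p)_{ij'}\big)&\geq\tfrac{p-1}{2}\Delta_i\ba_{s}-\delta_{s,i}-O(\ell)\geq\eta/2-O(\ell).
\end{align*}
Thus $v_r(\Phi^{(\ell)}-1)\geq c/16$ in both cases, and Lemma \ref{fuchs} gives
$$v_r((F_s^\infty)^{\pm1})\geq-O(1),\qquad v_r(F_s(u^p)-1)\geq c/16 .$$

Put $M_{s+1}=Y_{s+1}^{-1}\lambda_su^{pa_s^0}$. By \eqref{two},
$$\tilde M_{s+1}=w_{s+1}^{-1}(F^\infty_{s+1})^{-1}\lambda_s,\qquad\tilde A_{s+1}=\tilde M_{s+1}F_s(u^p).$$
So Lemma \ref{descent} applies with $\kappa=O(1)$. As $\bar Y=u^{b^0}w$, the reduction of $M$ is \eqref{answer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formulaQ}]
The module \eqref{answer} splits along the cycles of $w$. Let $J$ be a cycle of length $d$, let $j\in J$ and put $i=w^{-1}(j)$. Then
$$\varphi^d(\bar y_i)=\Big(\prod_{i'\in J}\bar\lambda_{i'}\Big)\,u^{-(\mu_j+p\mu_{w(j)}+\dots+p^{d-1}\mu_{w^{d-1}(j)})}\,\bar y_i .$$
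This is the $\varphi$-module of the stated induced representation. The Frobenius matrix is constant in the basis $u^{\gamma_i}\bar y_i$. So inertia acts through the tame characters attached to the classes of the $\gamma_i$ in $\Z_{(p)}/\Z$. These classes are distinct, so the summands are irreducible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) Choose $\ba\in\mathfrak a\cap\Z_{(p)}^n$ within $1$ of $\nu/(p-1)$, and form the frame of the second kind. In Gouv\^ea's range $\Delta_i\ba\geq\sigma_i-2$. By Proposition \ref{frame}(b) and (c), $v_1(F)\geq-O(\ell)$. The $i$-th row of $Z$ contains the term $u^{\bb_i}$, so $\bb_i\geq\ba_i+\nu_i-O(\ell)$. Both $\bb$ and $\ba+\nu$ have the same sum. Therefore $\bb=p\nu/(p-1)+O(\ell)$. If $c'$ is large compared to $c$, then $b^0\in p\,\mathfrak a$ and $\dist(b_i^0-b_j^0,p\Z)\geq c\ell$. This implies \eqref{dioph}.

(b) The determinants $\tau$ do not involve the $\alpha_i$. So the same eigenbasis is regular and balanced, and $b^\bullet$, $w$ and the $\bar\lambda_i$ are unchanged.

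(c) Scaling each $\be_i$ by $t_i$ multiplies $\alpha_i\lambda_i$ by $t_i/t_{w(i)}$, when $b^\bullet$ is kept fixed. So the product of the $\alpha_i\lambda_i$ over a cycle $J$ does not depend on the scaling, and it lies in $E_0^\times$. Its valuation is $\sum_{i\in J}\nu_i$.
\end{proof}

\end{document}
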